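\documentclass[10pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[a4paper]{geometry}

\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSigmaL}{\mathrm{P}\Sigma\mathrm{L}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Od}{\mathcal{O}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{proposition}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{nim}[thm]{}
\newtheorem{remark}[thm]{Remark}

\title{Block extensions, central characters, and\\ non-basic Morita equivalences}
\author{Claude}
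\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $(\mathcal{K},\Od,k)$ be a $2$-modular system, let $q$ be an odd prime power, and let $G_q$ be the extension of $\PSL_2(q^2)$ by its field automorphism of order $2$. We prove that the Morita equivalence class of the principal block of $\Z_2G_q$ depends only on the $2$-part of $q^2-1$, whereas its basic Morita equivalence class also determines $q$ modulo $4$. In particular, the principal $2$-blocks of $S_6$ and $\PSigmaL_2(25)$ are Morita equivalent over $\Od$, but no Morita equivalence between them has an endopermutation source. This disproves the conjecture that all Morita equivalences between blocks over $\Od$ have endopermutation sources. We deduce that the bimodules with endopermutation source may form a non-normal subgroup of arbitrarily large index in the Picard group of a block.
\end{abstract}

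\section{Introduction}\label{s:intro}

The purpose of this paper is to show that Morita equivalent blocks in characteristic zero need not be basic Morita equivalent. Fix a $p$-modular system $(\mathcal{K},\Od,k)$ in which $\mathcal{K}$ has characteristic zero and $k$ is algebraically closed. Following L.~Puig \cite[Chapter 7]{Pu}, a Morita equivalence between two blocks is called basic if the bimodule inducing it has an endopermutation source. Such an equivalence preserves defect groups and fusion systems, and it yields Morita equivalences between the corresponding blocks of centralizers of $p$-subgroups.

A folklore conjecture, recorded for instance in \cite[Section 1]{Hu26}, asserts that every Morita equivalence between blocks over $\Od$ is basic. For self-equivalences of a block $\Lambda$, it says that the Picard group $\Pic(\Lambda)$ equals the subgroup $\mathcal{E}(\Lambda)$ of bimodules with endopermutation source studied by R.~Boltje, R.~Kessar and M.~Linckelmann \cite{BKL}. This form of the problem is raised in \cite{Liv} and \cite{LM}. The conjecture holds for nilpotent blocks by \cite[Theorem 8.2]{Pu}, which rests on the rigidity theorem of A.~Weiss \cite{We}. The equality $\Pic(\Lambda)=\mathcal{E}(\Lambda)$ is known, among other cases, for cyclic and Klein four defect groups \cite{BKL}, and for normal defect groups when $p$ is odd \cite{LM}. The analogous statement over $k$ is false. By \cite{GMR}, Morita equivalent blocks over $k$ may even have non-isomorphic defect groups, but those equivalences do not lift to $\Od$. To our knowledge, no non-basic Morita equivalence over $\Od$ has been given before.

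Our examples come from the method used by T.~Cocone\c t, A.~Marcus and C.-C.~Todea \cite[Lemma 6.4]{CMT} for extensions of nilpotent and inertial blocks. To pass from a Morita equivalence between blocks of normal subgroups to a graded one between block extensions, one splits the Clifford extension of the given bimodule. In \cite{CMT}, the splitting over a Sylow $p$-subgroup is either vacuous or supplied by a Dade algebra, and the resulting equivalences are basic (see \cite{ZZ} for later results on inertial blocks). Here we obtain the splitting from congruences between central characters, and these carry no information about sources.

The groups we use are the following. For an odd prime power $q$, let $H=\PSL_2(q^2)$, let $\sigma$ be the automorphism of $H$ induced by $\lambda\mapsto\lambda^q$, and let $b$ be the principal block idempotent of $\Z_2H$. Put
\[G=G_q=H\rtimes\langle\sigma\rangle,\qquad \bar G=G/H,\qquad A=\Z_2Gb,\qquad B=\Z_2Hb.\]
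Since $\bar G$ has order $2$, the $\bar G$-graded algebra $A$ is the principal block of $\Z_2G$. Primed letters denote the same objects for a second odd prime power $q'$, and $RA$ stands for $R\otimes_{\Z_2}A$.

\begin{thm}\label{thmA} Let $p=2$, and assume that $q^2-1$ and $q'^2-1$ have the same $2$-part $2^n$.

{\rm a)} The groups $G$ and $G'$ have Sylow $2$-subgroups isomorphic to $D_{2^n}\times C_2$, and their $2$-fusion systems are isomorphic.

{\rm b)} There is a $\bar G$-graded Morita equivalence between $A$ and $A'$ whose identity component is a Morita equivalence with trivial source between $B$ and $B'$. In particular, $\Od A$ and $\Od A'$ are Morita equivalent.

{\rm c)} If $q\not\equiv q'\pmod 4$ and $R\in\{\Od,k\}$, then there is no basic Morita equivalence, and not even a basic stable equivalence, between $RA$ and $RA'$.
\end{thm}

By Dirichlet's theorem, pairs $(q,q')$ as in c) exist for every $n\ge3$. The smallest is $(3,5)$, where $G\simeq S_6$, $G'=\PSigmaL_2(25)$, and the defect groups have order $16$. Note that c) concerns all equivalences between the two blocks, so it also refutes the weaker conjecture that Morita equivalent blocks over $\Od$ admit some basic Morita equivalence.

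Direct products give the corresponding result for self-equivalences.

\begin{thm}\label{thmB} Let $q$ and $q'$ be as in Theorem \ref{thmA}~{\rm c)}, and let $m\ge1$. For $0\le j\le m$, let $\Lambda_j$ be the principal block of $\Od(G^j\times G'^{\,m-j})$.

{\rm a)} The blocks $\Lambda_0,\dots,\Lambda_m$ are Morita equivalent, and no two of them are basic Morita equivalent.

{\rm b)} The index of $\mathcal{E}(\Lambda_j)$ in $\Pic(\Lambda_j)$ is at least $\binom mj$. If $m\ge3$ and $0<j<m$, then $\mathcal{E}(\Lambda_j)$ is not normal in $\Pic(\Lambda_j)$.
\end{thm}

For example, $\Pic(\Lambda)\ne\mathcal{E}(\Lambda)$ for the principal block $\Lambda$ of $\Od(S_6\times\PSigmaL_2(25))$. All our examples have $p=2$, and we leave the conjecture open for odd primes. In view of Theorem \ref{thmA}~a), they do not decide whether Morita equivalences over $\Od$ preserve defect groups and fusion systems.

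Section \ref{s:prelim} collects the results that we quote. In Section \ref{s:lift} we compute the obstruction to lifting a Morita equivalence when the grading group acts by inner automorphisms, and we derive a criterion in terms of congruences, valid for every prime. Section \ref{s:local} describes the local structure of $G_q$, and Section \ref{s:class} gives the eigenvalues of the class sum of $\sigma$. Theorem \ref{thmA} is proved in Section \ref{s:main}, and Theorem \ref{thmB} in Section \ref{s:pic}.

\section{Preliminaries and known results}\label{s:prelim}

Our general references are \cite{Li18} for blocks and \cite{Ma} for graded algebras. Modules are finitely generated.

\begin{nim} Let $X$ and $Y$ be finite groups, and let $R\in\{\Z_p,\Od,k\}$. An $(RX,RY)$-bimodule is regarded as an $R(X\times Y)$-module, and its vertices and sources are taken in this sense. We write $B_0(RX)$ for the principal block algebra. Its identity element has coefficients in $\Z_p$ (or in $\F_p$), so $B_0(RX)=R\otimes_{\Z_p}B_0(\Z_pX)$.

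We denote by $\ell(X)$ the number of isomorphism classes of simple $B_0(kX)$-modules, and by $\mu(X)$ the largest entry of the Cartan matrix of $B_0(kX)$. Both numbers are Morita invariants of $B_0(kX)$, and both are multiplicative on direct products.
\end{nim}

\begin{nim}\label{n:res} Restrictions, conjugates and direct summands of endopermutation modules for $p$-groups are endopermutation modules. Hence, by the Mackey formula, if an indecomposable $RX$-module has an endopermutation source, then so has every indecomposable summand of its restriction to a subgroup of $X$.

For a block algebra $\Lambda$ over $\Od$, the group $\Pic(\Lambda)$ consists of the isomorphism classes of bimodules inducing $\Od$-linear Morita self-equivalences of $\Lambda$. Those with an endopermutation source form a subgroup $\mathcal{E}(\Lambda)$, see \cite{BKL}.
\end{nim}

\begin{nim}\label{n:puig} Let $R\in\{\Od,k\}$. By a \emph{basic stable equivalence} between two blocks over $R$ we mean a stable equivalence of Morita type induced by an indecomposable bimodule with endopermutation source and its dual. Basic Morita equivalences are a special case.

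By a theorem of Puig \cite[7.7.4]{Pu} (see also \cite{Li15} and \cite{Hu24}), a basic stable equivalence between blocks of $RX$ and $RY$ identifies a defect group $P$ of the first block with a defect group of the second, in such a way that for every subgroup $1\ne Q\le P$ the corresponding blocks of $kC_X(Q)$ and $kC_Y(Q)$ are Morita equivalent. For principal blocks, $P$ is a Sylow $p$-subgroup, and the local blocks are principal by Brauer's third main theorem. We only need the following consequence.

\emph{If there is a basic stable equivalence between $B_0(RX)$ and $B_0(RY)$, then for every $x\in X$ of order $p$ there is $y\in Y$ of order $p$ such that $B_0(kC_X(x))$ and $B_0(kC_Y(y))$ are Morita equivalent.}
\end{nim}

In the rest of this section $p=2$, and $q$ is an odd prime power. We write $2^n$ for the $2$-part of $q^2-1$, so that $n\ge3$, and we define $\varepsilon\in\{1,-1\}$ by $q\equiv\varepsilon\pmod4$. Then $\varepsilon q+1\equiv2\pmod4$, and therefore
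\begin{equation}\label{eq:q}\varepsilon q\equiv1+2^{n-1}\pmod{2^n}.\end{equation}
Characters take values in an algebraic closure $\bar\Q_2$ of $\Q_2$.

\begin{nim}\label{n:groups} The following facts are classical, see \cite[II.8]{Hup}. The Sylow $2$-subgroups of $H=\PSL_2(q^2)$ are dihedral of order $2^n$. The centralizer in $H$ of an involution is dihedral of order $q^2-1$. Every Klein four-subgroup $V$ of $H$ satisfies $C_H(V)=V$ and $N_H(V)\simeq S_4$.

A Sylow $2$-subgroup $D$ of $\PGL_2(q)$ is also dihedral of order $2^n$, and $D\cap\PSL_2(q)$ is a non-cyclic subgroup of index $2$ in $D$. Every four-subgroup of $\PSL_2(q)$ lies in a subgroup of $\PSL_2(q)$ isomorphic to $A_4$.
\end{nim}

\begin{nim}\label{n:PSL} For the characters of $H$ and their $2$-decomposition numbers we refer to \cite{Bo} and \cite{Bu}. Let $F=\F_{q^2}$. For a character $\theta$ of $F^\times$ with $\theta(-1)=1$, consider the space
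\[V_\theta=\{f:F^2\setminus\{0\}\to\bar\Q_2\mid f(\lambda v)=\theta(\lambda)f(v)\text{ for all }\lambda\in F^\times\text{ and all }v\}.\]
The action $(gf)(v)=f(g^{-1}v)$ of $\SL_2(F)$ makes $V_\theta$ an $H$-module of dimension $q^2+1$.

If $\theta=1$, then $V_\theta$ has character $1+\St$, where $\St$ is irreducible of degree $q^2$. If $\theta$ has order $2$, then $V_\theta$ has character $\eta_1+\eta_2$, where $\eta_1$ and $\eta_2$ are distinct irreducible characters of degree $(q^2+1)/2$, interchanged by $\PGL_2(F)$. Otherwise $V_\theta$ affords an irreducible character $\chi_\theta=\chi_{\theta^{-1}}$.

The principal $2$-block of $H$ contains exactly $1$, $\St$, $\eta_1$, $\eta_2$ and the $2^{n-2}-1$ characters $\chi_\theta$ with $\theta^{2^{n-1}}=1\ne\theta^2$. It has three irreducible Brauer characters $1,\varphi_1,\varphi_2$, and on elements of odd order we have
\begin{equation}\label{eq:dec}\St=1+\varphi_1+\varphi_2,\qquad\eta_i=1+\varphi_i,\qquad\chi_\theta=2\cdot1+\varphi_1+\varphi_2.\end{equation}
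Thus the diagonal Cartan invariant is $2^n$ for the trivial module, and $2^{n-2}+1$ for the two other simple modules.
\end{nim}

\begin{nim}\label{n:PGL} The principal $2$-block of $\PGL_2(q)$ has two irreducible Brauer characters, namely $1$ and a character $\varphi$ of degree $q-1$. Its ordinary characters have degrees $1,1,q,q$ and $q+\varepsilon$, the last one occurring $2^{n-2}-1$ times. Those of degrees $q-1$, $q$ and $q+1$ reduce to $\varphi$, $1+\varphi$ and $2\cdot1+\varphi$, respectively (see the tables in \cite{Er}). The Cartan matrix is therefore
\begin{equation}\label{eq:cartan}
\begin{pmatrix}2^n&2^{n-1}\\2^{n-1}&2^{n-2}+1\end{pmatrix}\ \text{ if }\varepsilon=1,\qquad
\begin{pmatrix}4&2\\2&2^{n-2}+1\end{pmatrix}\ \text{ if }\varepsilon=-1.
\end{equation}
\end{nim}

\begin{nim}\label{n:KL} Finally, we use a theorem of S.~Koshitani and C.~Lassueur \cite[Theorem 1.1]{KL}. \emph{If $r$ and $r'$ are odd prime powers such that $r-1$ and $r'-1$ have the same $2$-part $2^n\ge8$, then there is a Morita equivalence between $B_0(\bar\F_2\PSL_2(r))$ and $B_0(\bar\F_2\PSL_2(r'))$ induced by a bimodule with trivial source.} The structure of the corresponding $2$-adic orders was studied earlier by W.~Plesken \cite{Pl}.
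\end{nim}

\section{Inner extensions and Morita bimodules}\label{s:lift}

In this section the prime $p$ and the finite group $\bar G$ are arbitrary, and the letters $A$, $B$, $G$, $H$ do not have the special meaning given to them in the Introduction.

\begin{nim}\label{n:inner} Let $A$ be a $\bar G$-graded algebra over a commutative ring, with identity component $B$. We call $A$ \emph{inner} if each component $A_g$ contains a unit $c_g$ of $A$ which centralizes $B$; we take $c_1=1$. In this case $A_g=Bc_g$, and
\[c_gc_h=\beta(g,h)c_{gh}\]
for a cocycle $\beta\in Z^2(\bar G,Z(B)^\times)$, where $\bar G$ acts trivially on $Z(B)^\times$. The class $[\beta]$ does not depend on the choice of the $c_g$. The centralizer of $B$ in $A$ is the twisted group algebra $C=\bigoplus_gZ(B)c_g$, and multiplication is an isomorphism
\begin{equation}\label{eq:tensor}B\otimes_{Z(B)}C\simeq A\end{equation}
of $\bar G$-graded algebras. The use of this centralizer goes back to E.~C.~Dade \cite{Da}; see also \cite{Ku}, and \cite{KK} for central homogeneous units in extensions of $p$-power index.

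Let $A'$ be a second inner $\bar G$-graded algebra, with data $B'$, $c'_g$, $\beta'$, $C'$, and let $M$ be a $(B,B')$-bimodule inducing a Morita equivalence. Left multiplication identifies $Z(B)$ with the algebra of bimodule endomorphisms of $M$, and the rule $\zeta(z')x=xz'$ for $x\in M$ defines an isomorphism $\zeta:Z(B')\to Z(B)$. As in \cite[Section 6]{CMT}, we view $M$ as a module over the identity component $\Delta_1=B\otimes B'^{\mathrm{op}}$ of
\[\Delta=\bigoplus_{g\in\bar G}A_g\otimes A'_{g^{-1}}\subseteq A\otimes A'^{\mathrm{op}}.\]
\end{nim}

The next lemma makes explicit what it means for the Clifford extension of $M$ to split. Its second part is a case of \cite[Theorem 5.1.2]{Ma}, which has a short direct proof here.

\begin{lemma}\label{l:lift} {\rm a)} The $\Delta_1$-module $M$ extends to $\Delta$ if and only if $[\beta]=[\zeta\circ\beta']$ in $H^2(\bar G,Z(B)^\times)$.

{\rm b)} If this holds, then there is a $\bar G$-graded Morita equivalence between $A$ and $A'$ whose identity component is $M$.
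\end{lemma}

\begin{proof} a) The elements $d_g=c_g\otimes{c'_g}^{-1}$ are units of $\Delta$ which centralize $\Delta_1$. We have $\Delta=\bigoplus_g\Delta_1d_g$, and
\[d_gd_h=\bigl(\beta(g,h)\otimes\beta'(g,h)^{-1}\bigr)d_{gh}.\]
The factor in brackets acts on $M$ as left multiplication by $\gamma(g,h)=\beta(g,h)\zeta(\beta'(g,h))^{-1}$. In any extension of $M$ to $\Delta$, the element $d_g$ acts as a $\Delta_1$-automorphism, hence as some $z_g\in Z(B)^\times$. A family $(z_g)$ defines an extension exactly when $z_gz_h=\gamma(g,h)z_{gh}$ for all $g,h\in\bar G$. Such a family exists if and only if $\gamma$ is a coboundary.

b) After replacing $c_g$ by $z_g^{-1}c_g$, we have $\beta=\zeta\circ\beta'$. We may then identify $Z(B')$ with $Z=Z(B)$ through $\zeta$, and $C'$ with $C$. The Morita equivalence given by $M$ and its inverse $M^\vee$ is $Z$-linear. By (\ref{eq:tensor}), $M\otimes_ZC$ is a $\bar G$-graded $(A,A')$-bimodule with identity component $M$, and
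\[(M\otimes_ZC)\otimes_{A'}(M^\vee\otimes_ZC)\simeq(M\otimes_{B'}M^\vee)\otimes_ZC\simeq A\]
as graded bimodules. In the same way, the product in the other order is isomorphic to $A'$.
\end{proof}

\begin{nim}\label{n:setup} We now specialize to block extensions. Let $H\trianglelefteq G$ and $H'\trianglelefteq G'$ be finite groups whose quotients are identified with a cyclic group $\bar G=\langle g\rangle$ of order $m$. Let $b$ be a $G$-invariant block idempotent of $\Z_pH$, put $A=\Z_pGb$ and $B=\Z_pHb$, and let $b'$, $A'$, $B'$ be similar data for $G'$. Assume that $M$ induces a Morita equivalence between $B$ and $B'$.

Let $\Irr(B)$ be the set of irreducible $\bar\Q_p$-characters of $H$ belonging to $b$, and choose a partition $\Irr(B)=\mathcal{X}_1\cup\dots\cup\mathcal{X}_s$ into subsets stable under $\Gal(\bar\Q_p/\Q_p)$. Put
\[e_i=\sum_{\chi\in\mathcal{X}_i}\frac{\chi(1)}{|H|}\sum_{h\in H}\chi(h^{-1})h,\]
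and let $p^{a_i}$ be the largest among the $p$-parts of the integers $|H|/\chi(1)$ with $\chi\in\mathcal{X}_i$. The $e_i$ are orthogonal central idempotents with sum $b$. The coefficients of $p^{a_i}e_i$ lie in $\Q_p$ and are integral over $\Z_p$, so
\begin{equation}\label{eq:idem}p^{a_i}e_i\in Z(B).\end{equation}
Let $\mathcal{X}'_i\subseteq\Irr(B')$ correspond to $\mathcal{X}_i$ under the character bijection induced by $M$, and let $e'_i$ be the associated idempotent. After extension of scalars, we have $\zeta(e'_i)=e_i$.
\end{nim}

\begin{proposition}\label{p:crit} In the situation of \ref{n:setup}, assume that there are elements $c\in Z(A)\cap A_g$ and $c'\in Z(A')\cap A'_g$, and units $w_i,w'_i\in\Z_p^\times$, such that
\begin{enumerate}
\item[{\rm(1)}] $c^m=\sum_iw_i^me_i$ and $(c')^m=\sum_i(w'_i)^me'_i$;
\item[{\rm(2)}] $w_i\equiv w'_i\pmod{p^{a_i}}$ for $1\le i\le s$.
\end{enumerate}
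Then there is a $\bar G$-graded Morita equivalence between $A$ and $A'$ whose identity component is $M$.
\end{proposition}

\begin{proof} By (1), multiplication by $c^m$ on the lattice $B$ has determinant in $\Z_p^\times$. Hence $c$ is a unit of $A$, and likewise $c'$ is a unit of $A'$. By (2) and (\ref{eq:idem}), the element
\[z=\sum_i\frac{w'_i}{w_i}\,e_i=b+\sum_i\frac{w'_i-w_i}{w_i}\,e_i\]
belongs to $Z(B)$. So does its inverse, for the same reason. Moreover,
\[(zc)^m=\sum_i(w'_i)^me_i=\zeta\bigl((c')^m\bigr).\]
The units $(zc)^j$ and $(c')^j$, for $0\le j<m$, show that $A$ and $A'$ are inner. With this choice of units, $\beta(g^i,g^j)$ equals $1$ if $i+j<m$, and equals $(zc)^m$ otherwise. The cocycle $\beta'$ is given by the same rule in terms of $(c')^m$. Thus $\beta=\zeta\circ\beta'$, and Lemma \ref{l:lift} applies.
\end{proof}

\section{The local structure of $G_q$}\label{s:local}

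From now on $p=2$, and we return to the groups $H=\PSL_2(q^2)$ and $G=H\rtimes\langle\sigma\rangle$, with $n$ and $\varepsilon$ as in Section \ref{s:prelim}.

\begin{nim}\label{n:cent} The fixed points of $\sigma$ in $\PGL_2(q^2)$ form the group $\PGL_2(q)$, as one sees by scaling a matrix so that one entry is $1$. This group lies in $H$, because every element of $\F_q$ is a square in $\F_{q^2}$. Therefore
\begin{equation}\label{eq:class}C_G(\sigma)=\PGL_2(q)\times\langle\sigma\rangle,\qquad|G:C_G(\sigma)|=\frac{q(q^2+1)}2.\end{equation}
This index is odd. Hence, if $D$ is a Sylow $2$-subgroup of $\PGL_2(q)$, then $P=D\times\langle\sigma\rangle\simeq D_{2^n}\times C_2$ is a Sylow $2$-subgroup of $G$.
\end{nim}

\begin{lemma}\label{l:inv} Let $x$ be an involution of $G$.

{\rm a)} If $x\in H$, then $\ell(C_G(x))=1$.

{\rm b)} If $x\notin H$, then $C_G(x)\simeq\PGL_2(q)\times C_2$. In this case $\ell(C_G(x))=2$ and $\mu(C_G(x))=\mu_\varepsilon$, where
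\[\mu_1=2^{n+1},\qquad\mu_{-1}=\max\{8,\,2^{n-1}+2\}<\mu_1.\]
\end{lemma}

\begin{proof} a) The dihedral group $C_H(x)$ has a normal $2$-complement, and it has index at most $2$ in $C_G(x)$. So $C_G(x)$ has a normal $2$-complement too, and its principal block has only one simple module.

b) Write $x=g\sigma$ with $g\in H$, so that $g\,\sigma(g)=1$. Regard $\sigma$ as the $q$-power Frobenius map of $\PGL_2(\bar\F_q)$. By Lang's theorem, $g=h^{-1}\sigma(h)$ for some $h\in\PGL_2(\bar\F_q)$. Then $1=g\,\sigma(g)=h^{-1}\sigma^2(h)$, so $h\in\PGL_2(q^2)$, and $x=h^{-1}\sigma h$ in the group $\PGL_2(q^2)\rtimes\langle\sigma\rangle$. As $h$ normalizes $H$, we get $C_H(x)\simeq C_H(\sigma)=\PGL_2(q)$, and clearly $C_G(x)=C_H(x)\times\langle x\rangle$. The Cartan matrix of $B_0(kC_G(x))$ is thus twice the relevant matrix in (\ref{eq:cartan}). The inequality $\mu_{-1}<\mu_1$ holds because $n\ge3$.
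\end{proof}

The fusion system, on the other hand, does not depend on $\varepsilon$.

\begin{proposition}\label{p:fusion} Up to isomorphism, the fusion system $\mathcal{F}_P(G)$ depends only on $n$.
\end{proposition}

\begin{proof} Put $D_0=D\cap\PSL_2(q)$ and $Z(D)=\langle z\rangle$. An automorphism of $D$ interchanges its two non-cyclic maximal subgroups, so the pair $(D,D_0)$ is determined by $n$ up to isomorphism. We describe $\mathcal{F}_P(G)$ in terms of this pair.

By Alperin's fusion theorem, $\mathcal{F}_P(G)$ is generated by the inner automorphisms of $P$ and the elements of odd order in the groups $\Aut_G(Q)$, where $Z(P)\le Q\le P$. Such a subgroup has the form $Q=V\times\langle\sigma\rangle$ with $V=Q\cap H\le D$. The group $\Aut_G(Q)$ stabilizes $V$ and acts trivially on $Q/V$. If $V$ is not a four-group, then $\Aut(V)$ is a $2$-group, and hence so is $\Aut_G(Q)$.

Let $V$ be a four-subgroup of $D$. By \ref{n:groups} we have $C_G(V)=Q$, so $N_G(Q)=N_G(V)$ and $\Aut_G(Q)\simeq\Aut_G(V)\simeq S_3$. Let $E_V$ be the normal subgroup of order $3$ in $\Aut_G(Q)$. Then $Q=V\times\langle t_V\rangle$, where $\langle t_V\rangle=C_Q(E_V)$, and this decomposition determines $E_V$. The involution $t_V$ is centralized by $N_G(Q)$, and in particular by the dihedral group $N_D(V)$ of order $8$. It follows that $t_V\in\{\sigma,z\sigma\}$.

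Now $t_V=\sigma$ if and only if $C_H(\sigma)=\PGL_2(q)$ induces an automorphism of order $3$ on $V$. By \ref{n:groups}, this happens if $V\le D_0$. It does not happen otherwise, because $V\cap\PSL_2(q)$ then has order $2$ and is invariant under the normalizer of $V$ in $\PGL_2(q)$. Thus all the groups $E_V$ are determined by $(D,D_0)$.
\end{proof}

\section{The class sum of the field automorphism}\label{s:class}

We need the values at $\sigma$ of the characters in the principal block of $G$. They are instances of Shintani descent (compare \cite{Sh}), but in rank one they can be computed directly. The two extensions to $G$ of an invariant irreducible character of $H$ take opposite values at $\sigma$, so signs are a matter of choice.

\begin{lemma}\label{l:values} Every $\chi\in\Irr(B)$ extends to $G$. For a suitable numbering of $\eta_1$ and $\eta_2$, the extensions of
\[1,\quad\St,\quad\eta_1,\quad\eta_2,\quad\chi_\theta\]
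take at $\sigma$ the values $\pm1$, $\pm q$, $\pm q$, $\pm1$, $\pm(q+\varepsilon)$, respectively.
\end{lemma}

\begin{proof} A bar denotes the action of $\lambda\mapsto\lambda^q$ on scalars, vectors and matrices over $F$, and $[v,w]$ denotes the determinant of $v,w\in F^2$. The space $V_\theta$ is a direct sum of one-dimensional subspaces, each consisting of the functions supported on one line of $F^2$. Exactly $q+1$ lines are stable under the bar, namely those spanned by vectors of $\F_q^2$. We construct extensions of $V_\theta$ to $G$ in two ways.

Suppose first that $\theta^q=\theta$. The formula $(Sf)(v)=f(\bar v)$ defines an operator on $V_\theta$ with $S^2=1$ and $Sg=\bar gS$ for $g\in\SL_2(F)$. It permutes the one-dimensional summands, and it is the identity on those belonging to stable lines. Letting $\sigma$ act as $S$, we obtain an extension in which $\sigma$ has trace $q+1$.

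Suppose next that $\theta^q=\theta^{-1}$ and $\theta\ne1$. Put
\[(Tf)(v)=\sum_{w:\,[\bar v,w]=1}f(w).\]
Then $(Tf)(\lambda v)=\theta(\bar\lambda)^{-1}(Tf)(v)=\theta(\lambda)(Tf)(v)$, so $T$ is an operator on $V_\theta$. We have $Tg=\bar gT$, since $\SL_2(F)$ preserves the determinant. Substituting $y=\bar w$, we find
\[(T^2f)(v)=\sum_{x\ne0}\bigl|\{y\in F^2\mid[v,y]=[y,x]=1\}\bigr|\,f(x).\]
The coefficient of $f(x)$ is $1$ if $x\notin Fv$, it is $q^2$ if $x=-v$, and it is $0$ for the other multiples of $v$. As $\theta\ne1$, the sum of $f$ over the non-zero vectors of any line vanishes. Hence $(T^2f)(v)=q^2f(-v)=q^2f(v)$, and we obtain an extension by letting $\sigma$ act as $q^{-1}T$.

The diagonal entry of $T$ at the line $Fv$ is $0$ if the line is stable. For each of the remaining $q^2-q$ lines it is $\theta(\delta)^{-1}$, where $\delta=[\bar v,v]\ne0$. We have $\bar\delta=-\delta$, so all these elements $\delta$ lie in one coset of $\F_q^\times$, and $\delta^2\in\F_q^\times$. Since $\theta^{q+1}=1$, the character $\theta$ is trivial on $\F_q^\times=(F^\times)^{q+1}$. Thus $\theta(\delta)$ is a sign independent of the line, and in this extension $\sigma$ has trace $\pm(q-1)$.

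We apply this to the characters listed in \ref{n:PSL}. For $\chi_\theta\in\Irr(B)$ we have $\theta^q=\theta^\varepsilon$ by (\ref{eq:q}), so one of the two constructions gives the value $\pm(q+\varepsilon)$. For $\theta=1$, the operator $S$ fixes the constant functions, which gives the values $1$ and $q$ for $1$ and $\St$.

Finally, let $\theta$ have order $2$, so that both constructions apply. The operator $S$ permutes the two simple $H$-submodules of $V_\theta$, and it stabilizes each of them because its trace is not zero. So $\eta_1$ and $\eta_2$ extend to $G$, with values $x_1$ and $x_2$ at $\sigma$ such that $x_1+x_2=q+1$. By Schur's lemma, $q^{-1}T$ agrees with $\pm S$ on each simple submodule. Its trace is $\pm(q-1)\ne\pm(q+1)$, so the two signs differ, and $x_1-x_2=\pm(q-1)$. Hence $\{x_1,x_2\}=\{q,1\}$.
\end{proof}

\begin{nim}\label{n:partition} With the numbering of Lemma \ref{l:values}, put
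\[\mathcal{X}_1=\{1\},\quad\mathcal{X}_2=\{\St\},\quad\mathcal{X}_3=\{\eta_1\},\quad\mathcal{X}_4=\{\eta_2\},\]
and let $\mathcal{X}_5$ consist of the characters $\chi_\theta$ in $\Irr(B)$. These five sets are distinguished by the degree, together with the square of the value of an extension at $\sigma$. Both numbers are rational, so each $\mathcal{X}_i$ is stable under $\Gal(\bar\Q_2/\Q_2)$. Since $|H|$ has $2$-part $2^n$ and $q^2+1\equiv2\pmod4$, the exponents defined in \ref{n:setup} are
\[a_1=a_2=a_3=a_4=n,\qquad a_5=n-1.\]
Let $c$ be the product of $b$ with the sum of the $G$-conjugates of $\sigma$. It is a central element of $A$, lying in the non-identity component.
\end{nim}

\begin{proposition}\label{p:class} Let $t=\varepsilon q$. Then $c^2=\sum_{i=1}^5w_i^2e_i$, where
\[w_1=\frac{t(t^2+1)}2,\quad w_2=\frac{t^2+1}2,\quad w_3=t^2,\quad w_4=t,\quad w_5=\frac{t(t+1)}2.\]
Each $w_i$ is an odd integer, and its residue modulo $2^{a_i}$ depends only on $n$.
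\end{proposition}

\begin{proof} If $\hat\chi$ extends $\chi\in\Irr(B)$, then by (\ref{eq:class}) the element $c$ acts on a module affording $\hat\chi$ as the scalar
\[\frac{q(q^2+1)}2\cdot\frac{\hat\chi(\sigma)}{\chi(1)}.\]
By Lemma \ref{l:values}, this scalar is $\pm w_i$ for $\chi\in\mathcal{X}_i$; for $i=5$, note that $q(q+\varepsilon)=t(t+1)$. As $c^2\in Z(B)$, the formula for $c^2$ follows.

By (\ref{eq:q}) we have $t=1+2^{n-1}u$ with $u$ odd, and by the definition of $n$ we have $t^2=1+2^nv$ with $v$ odd. Therefore $w_2=1+2^{n-1}v$, $w_1=w_2w_4$ and $w_5=t(1+2^{n-2}u)$. This gives
\[w_1\equiv w_3\equiv1,\quad w_2\equiv w_4\equiv1+2^{n-1}\pmod{2^n},\qquad w_5\equiv1+2^{n-2}\pmod{2^{n-1}}.\]
All five numbers are odd, because $n\ge3$.
\end{proof}

\begin{remark} The algebra $A$ is inner, but its class in $H^2(\bar G,Z(B)^\times)$ is not trivial; that is, $c^2$ is not a square in $Z(B)$. Indeed, on the class sum of $1\ne h\in H$, the central characters of $1$ and $\St$ differ by $|H:C_H(h)|(1-\St(h)q^{-2})$. Either $C_H(h)$ has odd order, or $h$ lies in a split torus and $\St(h)=1$. So the two central characters are congruent modulo $2^n$, while $w_1\not\equiv\pm w_2\pmod{2^n}$. The equivalence constructed below thus comes from the equality of two non-trivial cohomology classes.
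\end{remark}

\section{Morita equivalences that are not basic}\label{s:main}

We now assume that $q^2-1$ and $q'^2-1$ have the same $2$-part $2^n$. We write $\mathcal{X}'_1,\dots,\mathcal{X}'_5$ for the subsets of $\Irr(B')$ defined as in \ref{n:partition}. The first step is to descend the equivalence of \ref{n:KL} to $\Z_2$.

\begin{lemma}\label{l:base} There is a $(B,B')$-bimodule $M$ with trivial source which induces a Morita equivalence, and under which $\mathcal{X}_i$ corresponds to $\mathcal{X}'_i$ for $1\le i\le5$.
\end{lemma}

\begin{proof} Put $k_0=\bar\F_2$. By \ref{n:KL}, applied to $q^2$ and $q'^2$, there is an indecomposable $k_0(H\times H')$-module $U$ with trivial source inducing a Morita equivalence between $k_0B$ and $k_0B'$. By \ref{n:PSL}, the trivial module is singled out in either block by its Cartan invariant. Hence $U\otimes_{k_0H'}k_0\simeq k_0$, so $U$ has the trivial $k_0(H\times H')$-module as a quotient.

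Let $\Omega$ be the set of cosets of a vertex of $U$ in $H\times H'$. Then $U$ is a summand of $k_0\Omega$. As $\Hom_{H\times H'}(k_0\Omega,k_0)$ is one-dimensional, any decomposition of $k_0\Omega$ into indecomposables has exactly one term with a trivial quotient (the Scott module), and this term is isomorphic to $U$. Let $U_0$ be an indecomposable summand of $\F_2\Omega$ with a trivial quotient. The indecomposable summands of $k_0\otimes U_0$ are Galois conjugate to one another, so they all have a trivial quotient. It follows that $k_0\otimes U_0\simeq U$. Endomorphisms of permutation modules lift to $\Z_2$, and hence so do idempotent endomorphisms. Therefore $U_0\simeq\F_2\otimes M$ for a summand $M$ of $\Z_2\Omega$.

Since $k_0\otimes M\simeq U$, the lattice $M$ is a $(B,B')$-bimodule which is projective on both sides. Consider the natural maps
\[B\to\End_{B'^{\mathrm{op}}}(M),\qquad\Hom_{B'^{\mathrm{op}}}(M,B')\otimes_BM\to B'.\]
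Their formation commutes with extension of scalars, and over $k_0$ they are isomorphisms. By Nakayama's lemma both are surjective, and the first is bijective by comparison of ranks. Thus $M$ induces a Morita equivalence between $B$ and $B'$.

The character bijection given by $M$ preserves the number of irreducible Brauer constituents, counted with multiplicities. By (\ref{eq:dec}), this number is $1,3,2,2,4$ on $\mathcal{X}_1,\dots,\mathcal{X}_5$, respectively. So $\mathcal{X}_i$ corresponds to $\mathcal{X}'_i$, except that the indices $3$ and $4$ may be interchanged. In that case we twist $M$ by the automorphism of $H$ induced by an element of $\PGL_2(q^2)\setminus H$. This interchanges $\eta_1$ and $\eta_2$, preserves the other three sets, and keeps the source trivial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}] a) This is contained in \ref{n:cent} and Proposition \ref{p:fusion}.

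b) Take $M$ as in Lemma \ref{l:base}, and $c$, $c'$ as in \ref{n:partition}. Proposition \ref{p:class}, applied to $q$ and to $q'$, gives conditions (1) and (2) of Proposition \ref{p:crit} with $p=m=2$. Hence there is a $\bar G$-graded Morita equivalence between $A$ and $A'$ with identity component $M$. Extension of scalars gives Morita equivalences over $\Od$ and over $k$.

c) By assumption, $\varepsilon'=-\varepsilon$. Suppose that there is a basic stable equivalence between $RA$ and $RA'$. By \ref{n:puig}, there is an involution $y\in G'$ such that $B_0(kC_G(\sigma))$ and $B_0(kC_{G'}(y))$ are Morita equivalent. Then $\ell(C_{G'}(y))=\ell(C_G(\sigma))=2$, so $y\notin H'$ by Lemma \ref{l:inv}. Comparing the largest Cartan invariants, we get $\mu_\varepsilon=\mu_{-\varepsilon}$, which contradicts the same lemma.
\end{proof}

\begin{remark} For $S_6$ and $\PSigmaL_2(25)$ we have $n=3$, and the numerical content of the proof is the following.
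\[\begin{array}{c|c|c|c}
G&\text{degrees in }\mathcal{X}_1,\dots,\mathcal{X}_5&(w_1,\dots,w_5)&C_G(\sigma)\\\hline
S_6&1,\ 9,\ 5,\ 5,\ 10&(-15,\ 5,\ 9,\ -3,\ 3)&S_4\times C_2\\
\PSigmaL_2(25)&1,\ 25,\ 13,\ 13,\ 26&(65,\ 13,\ 25,\ 5,\ 15)&S_5\times C_2
\end{array}\]
The two vectors $(w_i)$ agree modulo $(8,8,8,8,4)$, which gives the Morita equivalence. The principal blocks of the two centralizers have Cartan matrices $\left(\begin{smallmatrix}8&4\\4&6\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}16&8\\8&6\end{smallmatrix}\right)$, which excludes a basic one.
\end{remark}

\section{Direct products and Picard groups}\label{s:pic}

\begin{nim} Let $q$ and $q'$ be as in Theorem \ref{thmA}~c), and put $\Gamma_j=G^j\times G'^{\,m-j}$, so that
\[\Lambda_j=(\Od A)^{\otimes j}\otimes(\Od A')^{\otimes(m-j)}.\]
Let $\tilde M$ be an $(\Od A,\Od A')$-bimodule inducing a Morita equivalence. It is indecomposable, and by Theorem \ref{thmA}~c) its source is not an endopermutation module. For fixed $j$, put $M_i=\tilde M$ if $i\le j$, and $M_i=\Od A'$ if $i>j$. Then
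\[L=M_1\otimes_\Od\dots\otimes_\Od M_m\]
induces a Morita equivalence between $\Lambda_j$ and $\Lambda_0$, whose inverse is given by the $\Od$-dual $L^*$.
\end{nim}

\begin{proof}[Proof of Theorem \ref{thmB}] a) We have just seen that the blocks $\Lambda_j$ are Morita equivalent. By Lemma \ref{l:values} and (\ref{eq:dec}), the three irreducible Brauer characters of $B$ are $G$-invariant. As $\bar G$ is a $2$-group, it follows that $\ell(G)=3$, and likewise $\ell(G')=3$.

Let $x=(x_1,\dots,x_m)$ be an involution of $\Gamma_j$. By Lemma \ref{l:inv}, the $i$-th component contributes to $\ell(C_{\Gamma_j}(x))$ a factor $3$ if $x_i=1$, a factor $1$ if $x_i$ is an involution of $H$ or $H'$, and a factor $2$ otherwise. Hence $\ell(C_{\Gamma_j}(x))=2^m$ if and only if all the components are of the last kind. Such involutions exist, and for each of them
\[\mu(C_{\Gamma_j}(x))=\mu_\varepsilon^{\,j}\,\mu_{-\varepsilon}^{\,m-j}.\]
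This number determines $j$, because $\mu_\varepsilon\ne\mu_{-\varepsilon}$. By \ref{n:puig}, there is no basic stable equivalence between $\Lambda_j$ and $\Lambda_{j'}$ when $j\ne j'$.

b) A permutation $\pi\in S_m$ acts on $\Lambda_0=(\Od A')^{\otimes m}$ by moving the $i$-th factor to the position $\pi(i)$. Let $Y_\pi$ be the regular $\Lambda_0$-bimodule with its right action twisted by this automorphism. We obtain a group homomorphism
\[\rho:S_m\to\Pic(\Lambda_j),\qquad\pi\mapsto X_\pi=L\otimes_{\Lambda_0}Y_\pi\otimes_{\Lambda_0}L^*.\]
After regrouping the direct factors of $\Gamma_j\times\Gamma_j$, the module $X_\pi$ is the outer tensor product of the $m$ bimodules $M_{\pi(i)}\otimes_{\Od A'}M_i^*$.

If $\pi$ stabilizes $\{1,\dots,j\}$, then each of these bimodules is isomorphic to $\Od A$ or to $\Od A'$, and $X_\pi$ has trivial source. Otherwise there is $i>j$ with $\pi(i)\le j$, and the corresponding bimodule is $\tilde M$. The restriction of $X_\pi$ to the corresponding subgroup $G\times G'$ of $\Gamma_j\times\Gamma_j$ is then a direct sum of copies of $\tilde M$. By \ref{n:res}, the source of $X_\pi$ is not an endopermutation module. Consequently,
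\[\rho^{-1}(\mathcal{E}(\Lambda_j))=S_j\times S_{m-j}.\]
This subgroup has index $\binom mj$ in $S_m$, which gives the lower bound. If $m\ge3$ and $0<j<m$, it is a proper subgroup containing a transposition, so it is not normal in $S_m$. Hence $\mathcal{E}(\Lambda_j)$ is not normal in $\Pic(\Lambda_j)$.
\end{proof}

\end{document}
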